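# The ultrafilter number at successor cardinals: Kunen's problem under CH

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kunen asked whether a uniform ultrafilter on $\omega_1$ can be generated by fewer than $2^{\aleph_1}$ sets. We show that the Continuum Hypothesis implies that it cannot. More generally, $\mathfrak u_\kappa=2^\kappa$ for every successor cardinal $\kappa$ with $\kappa^{<\kappa}=\kappa$. We also prove that every regular ultrafilter on an uncountable $\kappa=\kappa^{<\kappa}$ has maximal Tukey type. Finally, we prove in ZFC that $2^{\mu^+}=\max\{\mathfrak u_{\mu^+},\ \mathrm{cf}([2^\mu]^{\mu^+},\subseteq)\}$ for every regular $\mu$. The proofs give analogues of the Benhamou–Gitik witnesses to the failure of the Galvin property for ultrafilters that are given in advance.

## 1. Introduction

An ultrafilter $U$ on $\kappa$ is *uniform* if all its members have size $\kappa$. Its *character* $\chi(U)$ is the least size of a base for $U$. The *ultrafilter number* $\mathfrak u_\kappa$ is the least character of a uniform ultrafilter on $\kappa$. Always $\kappa^+\le\mathfrak u_\kappa\le 2^\kappa$.

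A long-standing problem of Kunen asks whether $\mathfrak u_{\omega_1}<2^{\aleph_1}$ is consistent. Following [BMS], we call the same question for $\mathfrak u_\kappa$ *Kunen's problem at $\kappa$*. Cardinal characteristics at $\kappa$ are usually studied under the hypothesis $\kappa^{<\kappa}=\kappa$, which for $\kappa=\omega_1$ is CH. We settle the problem in this setting at every successor cardinal.

### Previous results

- The inequality $\mathfrak u_\kappa<2^\kappa$ is consistent for supercompact $\kappa$. See [BFFM]; [BMS] also credits unpublished work of Carlson.
- From large cardinals, Raghavan and Shelah [RS] obtained the inequality at $\kappa=\aleph_{\omega+1}$ and at a weakly inaccessible $\kappa=2^{\aleph_0}$. With their method, Usuba [U] obtained $\mathfrak u_{\mu^+}<\mathfrak u_{\omega_1}$, and hence $\mathfrak u_{\mu^+}<2^{\mu^+}$, for a regular $\mu$. The examples at successor cardinals add many Cohen reals, so that $\kappa^{<\kappa}>\kappa$.
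- In the other direction, Benhamou, Moore and Serafin [BMS] gave several particular models in which every uniform ultrafilter on $\omega_1$ is Tukey-top, and so has character $2^{\aleph_1}$. From large cardinals they also obtained a uniform ultrafilter on $\omega_1$ that is not Tukey-top.
- At the singular cardinal $\aleph_\omega$, Wu [W] recently used a lower bound for the character of regular ultrafilters under pcf hypotheses.

Kunen's problem is listed as open in both [BMS] and [U]. To my knowledge it was open under CH, and at every other successor $\kappa$ under $\kappa^{<\kappa}=\kappa$.

### New results

**Theorem A.** *Let $\mu$ be any infinite cardinal, let $\kappa=\mu^+$, and assume $2^\mu=\kappa$. Then every uniform ultrafilter on $\kappa$ has character $2^\kappa$. In particular, CH implies $\mathfrak u_{\omega_1}=2^{\aleph_1}$.*

Thus an uncountable $\kappa=\kappa^{<\kappa}$ with $\mathfrak u_\kappa<2^\kappa$ must be weakly inaccessible. By [RS], the arithmetic hypothesis cannot be dropped from Theorem A. By [BFFM], the theorem does not extend to all $\kappa=\kappa^{<\kappa}$.

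The next theorem needs two definitions. "Almost all $\alpha$" always means "all $\alpha$ in some member of $U$".

- An ultrafilter $U$ on $\kappa$ is *$(\mu,\kappa)$-regular* if there are sets $s_\alpha\in[\kappa]^{<\mu}$, for $\alpha<\kappa$, such that each $\xi<\kappa$ lies in $s_\alpha$ for almost all $\alpha$. It is *regular* if it is $(\omega,\kappa)$-regular.
- A *$(\nu,\lambda)$-witness* for $U$ is a sequence $\langle Y_i:i\in I\rangle$ of members of $U$, with $|I|=\lambda$, such that $\bigcap_{i\in J}Y_i\notin U$ for every $J\in[I]^\nu$.

Such a sequence witnesses the failure of the Galvin property $\mathrm{Gal}(U,\nu,\lambda)$. An ultrafilter on $\kappa$ is *Tukey-top* if it has an $(\omega,2^\kappa)$-witness.

**Theorem B.** *Let $\omega\le\mu<\kappa=\kappa^{<\kappa}$. Every $(\mu,\kappa)$-regular ultrafilter on $\kappa$ has a $(\mu,2^\kappa)$-witness. In particular, every regular ultrafilter on $\kappa$ is Tukey-top.*

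The third theorem has no hypothesis on cardinal arithmetic. Write $\mathrm{cf}([\rho]^\kappa)$ for the least size of a $\subseteq$-cofinal subfamily of $[\rho]^\kappa$.

**Theorem C.** *Let $\mu$ be an infinite regular cardinal and $\kappa=\mu^+$. Then*
$$2^\kappa=\max\{\mathfrak u_\kappa,\ \mathrm{cf}([2^\mu]^\kappa)\}.$$
*If $2^\mu<\kappa^{+\kappa}$, then $2^\kappa=\max\{\mathfrak u_\kappa,2^\mu\}$.*

**Corollary D.** *If $\mathfrak u_{\omega_1}<2^{\aleph_1}$, then either $2^{\aleph_0}=2^{\aleph_1}\ge\aleph_3$ or $2^{\aleph_0}\ge\aleph_{\omega_1}$.*

We do not settle Kunen's problem with no assumption on the continuum. Corollary D shows where any remaining example must lie.

### The method

Our witnesses resemble the *strong witness* of Benhamou and Gitik [BG]. Let $j$ be the ultrapower embedding of $U$. They prescribe which members of $j(\langle Y_i:i\in I\rangle)$ contain the seed $[\mathrm{id}]_U$. Every member with a standard index $j(i)$ contains it. For every large $J\subseteq I$, some member with a nonstandard index in $j(J)$ omits it. Hence $\bigcap_{i\in J}Y_i\notin U$. Benhamou [B] later abstracted this pattern as a *thin cover*.

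In [BG] the pattern is produced for one specially constructed measure, by altering a Cohen generic. Here $U$ is given, and we cannot dictate what happens at standard indices. We therefore colour the indices with two colours inside the ultrapower, so that *both* colours occur on each $j(J)$. We then keep the standard indices of the more frequent colour. The proofs are written coordinatewise and use no forcing.

## 2. Preliminaries

We write ${}^\delta X$ for the set of functions from $\delta$ to $X$. For ordinal-valued functions defined almost everywhere, $f<_Ug$ means that $f(\alpha)<g(\alpha)$ for almost all $\alpha$, and similarly for $\le_U$. Functions on $\kappa$ are *eventually different* if any two of them agree only on a bounded subset of $\kappa$. When $\kappa=\mu^+$, we fix injections $e_\beta:\beta\to\mu$ for all $\beta<\kappa$.

The two lemmas in this section are known. We include proofs for completeness.

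**Lemma 1.** *Let $U$ be a uniform ultrafilter on an infinite cardinal $\kappa$.*

1. *$\chi(U)\ge\kappa^+$.*
2. *If $\omega\le\nu<\lambda$ and $U$ has a $(\nu^+,\lambda)$-witness, then $\chi(U)\ge\lambda$. In particular, this holds if $U$ has a $(\nu,\lambda)$-witness.*

*Proof.* (1) Given $B_\xi\in U$ for $\xi<\kappa$, recursively choose $a_\xi,b_\xi\in B_\xi$, all distinct. Neither $\{a_\xi:\xi<\kappa\}$ nor its complement contains any $B_\xi$. So the $B_\xi$ do not form a base.

(2) Each $Y_i$ contains a member of the base, and each member of the base is contained in $Y_i$ for at most $\nu$ indices $i$. Hence $\lambda\le\chi(U)\cdot\nu$. ∎

**Lemma 2** (Benda–Ketonen [BK]). *Let $\kappa=\mu^+$, and suppose there are $\kappa^{++}$ eventually different functions from $\kappa$ to $\kappa$. Then every uniform ultrafilter $U$ on $\kappa$ is $(\mu,\kappa)$-regular.*

*Proof.* For infinite $\theta$, a linear order of size greater than $\theta$ has an element with at least $\theta$ predecessors. Otherwise any subset of size $\theta$ would be cofinal, and the order would have size at most $\theta$.

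The given functions are linearly ordered by $<_U$. So among them there are $g^*$ and distinct $g_i$, for $i<\kappa^+$, such that
$$X_i=\{\alpha:g_i(\alpha)<g^*(\alpha)\}\in U.$$
For $\alpha\in X_i$ put $h_i(\alpha)=e_{g^*(\alpha)}(g_i(\alpha))<\mu$. If $\alpha\in X_i\cap X_k$ and $g_i(\alpha)\ne g_k(\alpha)$, then $h_i(\alpha)\ne h_k(\alpha)$. Thus the $h_i$ are also linearly ordered by $<_U$. After reindexing, we may assume that $h_\xi<_Uh_\kappa$ for all $\xi<\kappa$.

For $\xi<\kappa$ choose $\beta_\xi<\kappa$ such that $g_\xi(\alpha)\ne g_\eta(\alpha)$ whenever $\eta<\xi$ and $\alpha\ge\beta_\xi$. For $\alpha\in X_\kappa$ let
$$s_\alpha=\{\xi<\kappa:\ \alpha\in X_\xi,\ \alpha\ge\beta_\xi,\ h_\xi(\alpha)<h_\kappa(\alpha)\},$$
and let $s_\alpha=\emptyset$ otherwise. Each $\xi$ lies in $s_\alpha$ for almost all $\alpha$. For $\alpha\in X_\kappa$, the map $\xi\mapsto h_\xi(\alpha)$ injects $s_\alpha$ into the ordinal $h_\kappa(\alpha)<\mu$. So $|s_\alpha|<\mu$. ∎

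## 3. Proofs of Theorems A and B

Two binary sequences are *comparable* if one is an initial segment of the other. For $A\subseteq{}^\delta2$ and $\varepsilon\le\delta$, write $A{\restriction}\varepsilon=\{a{\restriction}\varepsilon:a\in A\}$.

**Lemma 3.** *Let $\theta$ be an infinite regular cardinal and let $|L|<\theta$. For each $l\in L$, let $\delta_l$ be an ordinal and let $A_l\subseteq{}^{\delta_l}2$ have size at least $\theta$. Then there are $a_l\in A_l$ such that $a_k$ and $a_l$ are incomparable whenever $k\neq l$.*

*Proof.* Let $D=\{\delta_l:l\in L\}$. Let $\varepsilon_l$ be the least $\varepsilon\in D$ such that $\varepsilon\le\delta_l$ and $|A_l{\restriction}\varepsilon|\ge\theta$. Put
$$F=\bigcup\{A_l{\restriction}\varepsilon:\ l\in L,\ \varepsilon\in D,\ \varepsilon<\varepsilon_l\}.$$
This is a union of fewer than $\theta$ sets of size less than $\theta$, so $|F|<\theta$. We can therefore choose $A'_l\subseteq A_l\setminus F$ of size $\theta$ on which the map $a\mapsto a{\restriction}\varepsilon_l$ is injective.

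Well-order $L$ and choose $a_l\in A'_l$ recursively. At step $l$, consider a previously chosen sequence $b$. Its length $\varepsilon$ lies in $D$, and $b\notin F$.

- If $\varepsilon<\varepsilon_l$, then $A_l{\restriction}\varepsilon\subseteq F$. So $b$ is comparable with no member of $A_l$.
- If $\varepsilon\ge\varepsilon_l$, then every member of $A'_l$ comparable with $b$ extends $b{\restriction}\varepsilon_l$. There is at most one such member.

So the previous choices exclude fewer than $\theta$ members of $A'_l$, and the recursion continues. ∎

**Proof of Theorem B.** Let $\langle s_\alpha:\alpha<\kappa\rangle$ witness that $U$ is $(\mu,\kappa)$-regular. Since $\kappa^{<\kappa}=\kappa$, the cardinal $\kappa$ is regular, $|{}^{<\kappa}2|=\kappa$, and $\kappa^\mu=\kappa$. So we can list as $\langle A_\xi:\xi<\kappa\rangle$ all sets $A$ of size $\mu$ such that $A\subseteq{}^\delta2$ for some $\delta<\kappa$.

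Fix $\alpha<\kappa$. The cardinal $\theta=\max\{\omega,|s_\alpha|^+\}$ is regular, and $|s_\alpha\times2|<\theta\le\mu$. Lemma 3, with $L=s_\alpha\times 2$, gives pairwise incomparable sequences
$$a(\alpha,\xi,i)\in A_\xi\qquad(\xi\in s_\alpha,\ i<2).$$
For $x\in{}^\kappa2$, let $c(x,\alpha)=1$ if $x$ extends $a(\alpha,\xi,1)$ for some $\xi\in s_\alpha$. Otherwise let $c(x,\alpha)=0$. By incomparability, for all $\xi\in s_\alpha$ and both $i<2$,
$$a(\alpha,\xi,i)\subseteq x\ \Longrightarrow\ c(x,\alpha)=i.\tag{1}$$

For each $x$, the function $c(x,\cdot)$ is constant on a member of $U$. So there are $i^*<2$ and $I\subseteq{}^\kappa2$ of size $2^\kappa$ such that
$$Y_x=\{\alpha:c(x,\alpha)=i^*\}\in U\qquad\text{for all }x\in I.$$
We claim that $\langle Y_x:x\in I\rangle$ is a $(\mu,2^\kappa)$-witness.

Let $J\in[I]^\mu$. Since $\kappa$ is regular and $\mu<\kappa$, there is $\delta<\kappa$ such that $x\mapsto x{\restriction}\delta$ is injective on $J$. Then $J{\restriction}\delta=A_\xi$ for some $\xi$.

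Suppose $\xi\in s_\alpha$. Some $x\in J$ extends $a(\alpha,\xi,1-i^*)$, and then $\alpha\notin Y_x$ by (1). Thus $\bigcap_{x\in J}Y_x$ is disjoint from $\{\alpha:\xi\in s_\alpha\}$. The latter set belongs to $U$, so the intersection does not. ∎

**Proof of Theorem A.** Let $U$ be a uniform ultrafilter on $\kappa=\mu^+=2^\mu$. Note that $\kappa^{<\kappa}=\kappa$. If $2^\kappa=\kappa^+$, apply Lemma 1(1).

Suppose $2^\kappa\ge\kappa^{++}$. Fix an injection $\pi:{}^{<\kappa}2\to\kappa$. The functions $g_x(\alpha)=\pi(x{\restriction}\alpha)$, for $x\in{}^\kappa2$, are eventually different. So $U$ is $(\mu,\kappa)$-regular by Lemma 2. By Theorem B it has a $(\mu,2^\kappa)$-witness. Lemma 1(2) now gives $\chi(U)=2^\kappa$. ∎

The case $\mu=\omega$ of these proofs also gives the following.

**Corollary 4.** *Assume CH. Every regular ultrafilter on $\omega_1$ is Tukey-top. If $2^{\aleph_1}>\aleph_2$, then every uniform ultrafilter on $\omega_1$ is Tukey-top.*

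Ketonen [K] proved that if there is a nonregular uniform ultrafilter on $\omega_1$, then $0^\#$ exists. So under CH, large cardinals are necessary for obtaining a uniform ultrafilter on $\omega_1$ that is not Tukey-top.

## 4. Proof of Theorem C

If $2^\mu>\kappa$, the sets $A_\xi$ can no longer be listed in order type $\kappa$. Instead, we colour a function according to the first place where it leaves a small set, using two disjoint stationary sets as the colours. Reading a colour from a stationary partition is a device familiar from Todorcevic [T]. The relevance of almost disjoint families and of the bound $\aleph_{\omega_1}$ is suggested by work on the directed set $\omega^{\omega_1}$ in [JP] and [BMS].

**Proposition 5.** *Let $\mu$ be infinite and regular, let $\kappa=\mu^+$, and let $U$ be a uniform $(\mu,\kappa)$-regular ultrafilter on $\kappa$. Suppose $\lambda>2^\mu$ is regular and $\mathcal G\subseteq{}^\kappa\kappa$ is a family of $\lambda$ eventually different functions. Then $U$ has a $((2^\mu)^+,\lambda)$-witness. Consequently $\chi(U)\ge\lambda$.*

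*Proof.* Let $\langle s_\alpha:\alpha<\kappa\rangle$ witness $(\mu,\kappa)$-regularity. Put $T={}^{<\kappa}\kappa$, so that $|T|=\kappa^\mu=2^\mu$. For $\alpha<\kappa$ and $\nu<\mu$ let
$$E(\alpha,\nu)=\{\xi<\alpha:e_\alpha(\xi)<\nu\}.$$
This set has size less than $\mu$. For $t\in T\cup{}^\kappa\kappa$, let $N_t(\alpha)$ be the least $\nu<\mu$ such that
$$t[s_\alpha\cap\operatorname{dom}t]\cap\alpha\subseteq E(\alpha,\nu).$$
Such a $\nu$ exists because $|s_\alpha|<\mu$ and $\mu$ is regular. Note that $N_{g\restriction\delta}\le N_g$ everywhere, for all $g\in{}^\kappa\kappa$ and $\delta<\kappa$.

**Step 1: a common bound.** We find $N:\kappa\to\mu$ and $\mathcal G_1\in[\mathcal G]^\lambda$ such that $N_{g\restriction\delta}\le_UN$ for all $g\in\mathcal G_1$ and $\delta<\kappa$.

If some $N:\kappa\to\mu$ satisfies $N_t\le_UN$ for all $t\in T$, take this $N$ and $\mathcal G_1=\mathcal G$. Otherwise no $N_g$ is such a bound. So for each $g\in\mathcal G$ there is $t\in T$ with $N_g<_UN_t$. As $\lambda$ is regular and $|T|<\lambda$, a single $t$ works for all $g$ in some $\mathcal G_1\in[\mathcal G]^\lambda$. Take $N=N_t$.

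Put $E_\alpha=E(\alpha,N(\alpha))$. Each set $g[\delta]$ is bounded in $\kappa$, and $U$ is uniform. Hence for all $g\in\mathcal G_1$ and $\delta<\kappa$,
$$g[s_\alpha\cap\delta]\subseteq E_\alpha\quad\text{for almost all }\alpha.\tag{2}$$

**Step 2: the colouring.** Partition $\{\delta<\kappa:\mathrm{cf}(\delta)=\mu\}$ into two stationary sets $S_0,S_1$. Let
$$d(g,\alpha)=\min\{\delta\in s_\alpha:g(\delta)\notin E_\alpha\}$$
when this set is nonempty. Let $c(g,\alpha)=1$ if $d(g,\alpha)$ is defined and belongs to $S_1$. Otherwise let $c(g,\alpha)=0$. Choose $i^*<2$ and $\mathcal G_2\in[\mathcal G_1]^\lambda$ such that
$$Y_g=\{\alpha:c(g,\alpha)=i^*\}\in U\qquad\text{for all }g\in\mathcal G_2.$$

**Step 3: these sets form a witness.** Let $J\subseteq\mathcal G_2$ have size $(2^\mu)^+$. For $t\in T$ put $J_t=\{h\in J:t\subseteq h\}$. The union of those $J_t$ that have size at most $2^\mu$ itself has size at most $2^\mu$. Fix $g\in J$ outside this union.

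For each $\varepsilon<\kappa$ we can then choose $K_\varepsilon\subseteq J_{g\restriction\varepsilon}$ of size $\mu$. These functions are eventually different, and $\mu<\mathrm{cf}(\kappa)$. So there is $b(\varepsilon)<\kappa$ such that the members of $K_\varepsilon$ take pairwise distinct values at every $\delta\ge b(\varepsilon)$. By stationarity, fix $\delta\in S_{1-i^*}$ such that $b(\varepsilon)<\delta$ for all $\varepsilon<\delta$.

By (2), the set
$$X=\{\alpha:\ \delta\in s_\alpha\text{ and }g[s_\alpha\cap\delta]\subseteq E_\alpha\}$$
belongs to $U$. We show that it is disjoint from $\bigcap_{h\in J}Y_h$.

Let $\alpha\in X$. Since $|s_\alpha|<\mu=\mathrm{cf}(\delta)$, there is $\varepsilon<\delta$ with $s_\alpha\cap\delta\subseteq\varepsilon$. The members of $K_\varepsilon$ take $\mu$ distinct values at $\delta$, whereas $|E_\alpha|<\mu$. So some $h\in K_\varepsilon$ has $h(\delta)\notin E_\alpha$.

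This $h$ agrees with $g$ on $s_\alpha\cap\delta$, so $h[s_\alpha\cap\delta]\subseteq E_\alpha$. Therefore $d(h,\alpha)=\delta$ and $c(h,\alpha)=1-i^*$. That is, $\alpha\notin Y_h$.

Thus $\bigcap_{h\in J}Y_h\notin U$, as required. The bound on $\chi(U)$ follows from Lemma 1(2). ∎

**Proof of Theorem C.** Put $\rho=2^\mu$, $\sigma=\mathrm{cf}([\rho]^\kappa)$ and $\theta=\max\{\mathfrak u_\kappa,\sigma\}$. Since $\sigma\le\rho^\kappa=2^\kappa$, we have $\theta\le2^\kappa$. By Lemma 1(1), $\theta\ge\kappa^+$. A cofinal subfamily of $[\rho]^\kappa$ covers $\rho$, so $\rho\le\sigma\cdot\kappa\le\theta$.

Suppose that $\theta<2^\kappa$, and let $\lambda=\theta^+$. Then $\lambda$ is regular, $\lambda>2^\mu$, and $\kappa^{++}\le\lambda\le 2^\kappa$.

The tree ${}^{<\kappa}2$ has size $\rho$. Fix a cofinal family of $\sigma$ of its subsets of size $\kappa$. For each $x\in{}^\kappa2$, the branch $\{x{\restriction}\alpha:\alpha<\kappa\}$ is contained in a member of this family. Since $\sigma<\lambda$, a single member $Z$ contains the branches of $\lambda$ distinct $x$.

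Fix an injection $\pi:Z\to\kappa$. For these $x$, the functions $\alpha\mapsto\pi(x{\restriction}\alpha)$ form a family of $\lambda$ eventually different functions from $\kappa$ to $\kappa$. By Lemma 2, every uniform ultrafilter on $\kappa$ is $(\mu,\kappa)$-regular. Proposition 5 gives $\mathfrak u_\kappa\ge\lambda>\theta$, a contradiction. This proves the first assertion.

For the second assertion, assume $\rho<\kappa^{+\kappa}$. Since $\rho\le 2^\kappa$, it suffices to show $\sigma\le\rho$. We prove $\mathrm{cf}([\nu]^\kappa)\le\rho$ by induction on the cardinals $\nu$ with $\kappa\le\nu\le\rho$.

- The case $\nu=\kappa$ is trivial.
- Suppose $\nu=\tau^+$ with $\tau\ge\kappa$. Every member of $[\nu]^\kappa$ is bounded in $\nu$. So $\mathrm{cf}([\nu]^\kappa)\le\nu\cdot\mathrm{cf}([\tau]^\kappa)\le\rho$.
- Suppose $\nu>\kappa$ is a limit cardinal. Then $\mathrm{cf}(\nu)\le\mu$, because $\nu<\kappa^{+\kappa}$. Take cardinals $\nu_i\in[\kappa,\nu)$, for $i<\mathrm{cf}(\nu)$, cofinal in $\nu$. Take cofinal families $\mathcal C_i\subseteq[\nu_i]^\kappa$ of size at most $\rho$. The unions $\bigcup_iZ_i$ with $Z_i\in\mathcal C_i$ are cofinal in $[\nu]^\kappa$, and there are at most $\rho^\mu=\rho$ of them. ∎

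**Proof of Corollary D.** Suppose $\mathfrak u_{\omega_1}<2^{\aleph_1}$ and $2^{\aleph_0}<\aleph_{\omega_1}$. By Theorem C, $2^{\aleph_1}=\max\{\mathfrak u_{\omega_1},2^{\aleph_0}\}$. Hence $2^{\aleph_0}=2^{\aleph_1}>\mathfrak u_{\omega_1}\ge\aleph_2$. ∎

## References

- **[B]** T. Benhamou, *On ultrapowers and cohesive ultrafilters*, arXiv:2410.06275.
- **[BFFM]** A. D. Brooke-Taylor, V. Fischer, S. D. Friedman and D. C. Montoya, *Cardinal characteristics at κ in a small u(κ) model*, Ann. Pure Appl. Logic 168 (2017).
- **[BG]** T. Benhamou and M. Gitik, *On Cohen and Prikry forcing notions*, arXiv preprint, April 2022.
- **[BK]** M. Benda and J. Ketonen, *Regularity of ultrafilters*, Israel J. Math. 17 (1974), 231–240.
- **[BMS]** T. Benhamou, J. T. Moore and L. Serafin, *Ultrafilters over successor cardinals and the Tukey order*, arXiv:2507.22307.
- **[JP]** T. Jech and K. Prikry, *Cofinality of the partial ordering of functions from ω₁ into ω under eventual domination*, Math. Proc. Cambridge Philos. Soc. 95 (1984).
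- **[K]** J. Ketonen, *Nonregular ultrafilters and large cardinals*, Trans. Amer. Math. Soc. 224 (1976), 61–73.
- **[RS]** D. Raghavan and S. Shelah, *A small ultrafilter number at smaller cardinals*, arXiv:1904.02379.
- **[T]** S. Todorcevic, *Partitioning pairs of countable ordinals*, Acta Math. 159 (1987).
- **[U]** T. Usuba, *Monotonicity of the ultrafilter number function*, arXiv:2501.14988.
- **[W]** F. Wu, *A large ultrafilter number at $\aleph_\omega$*, arXiv:2611.17643.
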